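# The torsion of uniform hypertrees in every dimension: a local part and a Cohen–Lenstra part

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T_n$ be a uniformly random $d$-dimensional hypertree on $n$ vertices, where $d\ge2$. We show that $H_{d-1}(T_n,\mathbb Z)$ has a canonical subgroup which is asymptotically Cohen–Lenstra distributed at every prime. With high probability, the quotient is annihilated by a combinatorially defined integer $M_d$. The $p$-torsion of the whole group is Cohen–Lenstra if and only if $p\nmid M_d$. In dimensions two and three this means that $p$ is odd, but every prime $p$ fails in all dimensions $d\ge C\log p$.

## 1 Introduction

A $d$-dimensional complex on $[n]$ is a *hypertree* if it has complete $(d-1)$-skeleton, exactly $\binom{n-1}{d}$ faces of dimension $d$, and finite homology in degree $d-1$ [Ka]. Let $T_n$ be chosen uniformly from these, and let $\Gamma_n=H_{d-1}(T_n,\mathbb Z)$. The *Cohen–Lenstra distribution* on finite abelian $p$-groups is
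$$\mu_p(B)=\frac1{|\operatorname{Aut}B|}\prod_{j\ge1}(1-p^{-j}).$$

**Conjecture 1** (Kahle, Lutz, Newman and Parsons [KLNP]). *For $d=2$ and every prime $p$, the $p$-part $\Gamma_{n,p}$ converges to $\mu_p$.*

Kahle and Newman [KN] made the same conjecture for the determinantal measure, which weights a hypertree by the squared order of its homology. Mészáros [M1] disproved that version at $p=2$, using cocycles supported on $5$-cycles. Jung [J] proved it for odd $p$.

We show that, for the uniform measure, cocycles of small support are the only obstruction to Cohen–Lenstra behaviour, in every dimension and at every prime.

Call a $(d-1)$-cocycle with values in $\mathbb Q/\mathbb Z$ *local* if its support has at most $\log^2n$ elements. Each local cocycle defines a character of $\Gamma_n$. Let $\Gamma_n^{\rm glob}$ be the common kernel of these characters, and let $\Gamma_n^{\rm loc}=\Gamma_n/\Gamma_n^{\rm glob}$.

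A *block* consists of a nonempty family $S$ of $d$-element sets and a family $A$ of $(d+1)$-element sets such that:

- $|A|=|S|$, and the submatrix $\partial[S,A]$ of the boundary matrix is nonsingular;
- every member of $A$ contains at least two members of $S$, and the containment graph on $S\cup A$ is connected;
- $S$ spans at least $|S|$ vertices.

Let $M_d$ be the least common multiple of the exponents of the groups $\operatorname{cok}\partial[S,A]$ over all blocks. Theorem 3 shows that it is finite.

**Theorem 2.** *Fix $d\ge2$.*

*(a) For any finite set of primes, the $p$-parts of $\Gamma_n^{\rm glob}$ converge jointly to independent groups with laws $\mu_p$.*

*(b) With probability tending to one, $M_d\Gamma_n^{\rm loc}=0$.*

*(c) For all finite abelian $p$-groups $B,B'$,*
$$\mathbb P(\Gamma_{n,p}^{\rm loc}\cong B,\ \Gamma_{n,p}\cong B')=\mathbb P(\Gamma_{n,p}^{\rm loc}\cong B)\,|\operatorname{Sur}(B',B)|\,\mu_p(B')+o(1).$$

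*(d) The group $\Gamma_{n,p}$ converges to $\mu_p$ if and only if $p\nmid M_d$. If $d\ge3$ and $p\mid M_{d-1}$, then the rank of $\Gamma_{n,p}$ is not tight.*

**Theorem 3.** *Every prime power dividing $M_d$ is at most $(d+1)^{2d}$, and $M_d\mid M_{d+1}$. The numbers $M_2$ and $M_3$ are nontrivial powers of $2$, while $3\mid M_4$. There is an absolute constant $C$ such that every prime $p$ divides $M_d$ for $d\ge C\log p$.*

Thus each prime has a critical dimension, and the Cohen–Lenstra law holds exactly below it. The case $d=2$ decides Conjecture 1. We do not determine the law of $\Gamma_n^{\rm loc}$, or the prime divisors of $M_d$ for $d\ge4$.

### 1.1 Background and discussion

The work on determinantal hypertrees [M1, M2, M3, J] expresses the probability that a cochain is a cocycle as a determinant. The uniform measure has no such formula, and we do not compute moments of $\Gamma_n$. Instead, we delete a few faces and resample them. The main task is to show that every cocycle of the remaining complex is either generated by local ones or equidistributed on a random face.

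Mészáros [M1] asked whether some extra algebraic structure explains the anomalous $2$-torsion. For the uniform measure, Theorem 2(c) identifies this structure as the surjection onto $\Gamma_n^{\rm loc}$.

Several ingredients come from earlier work. The study of small cocycles through their supports follows [M1, M2, J]. The entropy functional of Section 4 is of the type studied in [BC, BBS]. We combine it with pinning [Mo, RT], an entropy bound for hypergraph matchings in the spirit of [Lu], and the nibble [Rö]. The truncated Poisson core is familiar from random XORSAT [DM]. The hierarchy of heavy sets in Section 6 is modelled on [EK].

## 2 Preliminaries

Put $k=d+1$, $N=\binom{n-1}d$, $R=\lfloor(\log\log n)^2\rfloor$ and $T=T_n$. Positive constants $c,C$ may depend on the fixed parameters. "Whp" means with probability tending to one.

Subsets of $[n]$ of sizes $d-1$, $d$ and $d+1$ are called *ridges*, *cells* and *faces*. A complex is identified with its set $F$ of faces, and $\Gamma(F)=H_{d-1}(F,\mathbb Z)$. Hypertrees are the bases of the rank $N$ matroid of face boundaries over $\mathbb Q$.

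A face *meets* a set $S$ of cells if it contains one of them, and $T[S]$ is the set of faces of $T$ meeting $S$. A *leaf* is a cell of degree one. Distances and cycles refer to the incidence graph of cells and faces.

We regard $\mathbb Z/q$ as a subgroup of $\mathbb Q/\mathbb Z$. A cochain $f$ *violates* $\sigma$ if $\delta f(\sigma)\ne0$. Its *bias* is the average of $e^{2\pi i\,\delta f(\sigma)}$ over all oriented faces of the full simplex. For a cochain on $j$-element sets, [MW] gives
$$|\operatorname{supp}\delta f|\ge \frac n{j+1}\min_g|\operatorname{supp}(f+\delta g)|.\tag{1}$$

The basis generating polynomial of a matroid is Lorentzian [BH]; see also [AOV]. In particular, it is log-concave on the positive orthant. Every face lies in $T$ with probability $k/n$, so
$$\mathbb E\prod_{\sigma\in T}z_\sigma\le\exp\Big(\frac kn\sum_\sigma(z_\sigma-1)\Big),\qquad \mathbb P(A\subset T)\le\Big(\frac{ek}n\Big)^{|A|}.\tag{2}$$
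The second bound follows by taking $z_\sigma=n/k$ on $A$ and $z_\sigma=1$ elsewhere. The Lorentzian property also implies that $j!\,\mathbb P(|T\cap A|=j)$ is a log-concave sequence without internal zeros.

Let $T'$ arise from $T$ by deleting a uniform face and completing the result uniformly to a hypertree. The modified log-Sobolev inequality of [CGM] states that
$$\operatorname{Ent}(e^X)\le \tfrac N2\,\mathbb E\big[(e^{X(T)}-e^{X(T')})(X(T)-X(T'))\big].\tag{3}$$

Let $F^\circ$ be $F$ without the faces that contain a cell of degree greater than $\log n$.

**Lemma 4.** *Let $X$ be a function on complexes of maximum degree at most $\log n$. Suppose that $X$ depends only on the faces within distance $O(R)$ of a fixed set of at most $\omega$ cells, and that deleting a face changes $X$ by at most $n^{o(1)}$. Then, for $0<t\le\omega$,*
$$\mathbb P(|X(T^\circ)-\mathbb EX(T^\circ)|>t)\le2\exp\big(-t^2/(\omega n^{o(1)})\big).$$

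*Proof.* Put $Y_\sigma=X(T^\circ)-X((T-\sigma)^\circ)$. Since $(\log n)^{O(R)}=n^{o(1)}$, we have $|Y_\sigma|\le n^{o(1)}$, and at most $\omega n^{o(1)}$ of these numbers are nonzero. Given their common subcomplex, $T$ and $T'$ are independent and identically distributed. Hence (3) gives
$$\operatorname{Ent}(e^{\lambda X})\le C\lambda^2\,\mathbb E\Big[e^{\lambda X}\sum_{\sigma\in T}Y_\sigma^2\Big]$$
whenever $|\lambda|\max|Y_\sigma|\le1$. Apply Herbst's argument. ∎

In one round of *peeling* we delete all faces that contain a leaf. Let $K$ be what remains of $T$ after $R$ rounds, and let $G$ be the set of cells of $K$. A deleted face is *owned* by the first of its cells that was a leaf at the time of deletion. Cells that are neither owners nor in $G$ are *free*. Independence gives $|K|\le|G|$, so both $|G|-|K|$ and the number of free cells are $O(n^{d-1})$.

A function on cells is *quasirandom with mean $\alpha$* if, for each fixed $d$-uniform hypergraph with $e$ edges, its average product over all placements of that hypergraph tends to $\alpha^e$. For random functions we mean convergence in probability. We pass to subsequences so that the means considered below converge.

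**Lemma 5.** *Whp $T$ is* regular, *meaning that:*

1. *all degrees are at most $\log n$;*
2. *at most $n^{d-1/2}$ cells lie within distance $10R$ of a cycle of length at most $10R$;*
3. *every ridge lies in at most $0.358n/d$ leaves.*

*The indicator of $G$, the degree function of $K$ and the indicator of the leaves are quasirandom, with convergence in $L^2$.*

*Proof.* By (2), the first property fails with superpolynomially small probability. A cycle through $\ell$ faces spans at most $d+\ell-1$ vertices. Thus the expected number of cycles of length at most $10R$ is at most $n^{d-1+o(1)}$, which gives the second property.

Compare the degree of a cell with a Poisson variable of parameter $\mu=d+0.82$ conditioned to be positive. The ratio of their mass functions is log-concave. If this ratio exceeded one at $1$, the degree would be stochastically smaller. But its mean is $k-o(1)$, which exceeds $\mu+\mu/(e^\mu-1)$. The leaf probability $p_1$ therefore satisfies
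$$dp_1\le \frac{d\mu}{e^\mu-1}<0.3576.$$
Lemma 4 gives the third property.

Finally, consider a product of one of the three functions over two or more distinct cells. Choose a vertex that lies in some but not all of them. By Lemma 4, the average over its position of the factors containing it is concentrated within $n^{-1/3}$. So the expectation factorizes up to a polynomially small error. Induct on the number of cells, and apply the result to one copy and to two disjoint copies of a hypergraph. ∎

The next argument follows [J, Lemma 4.1], which builds on [ALLM].

**Lemma 6.** *Whp every nonzero $d$-cycle of $T$ modulo any prime has at least $cn^d$ faces.*

*Proof.* Take a connected component of the support, with $t\le n^d$ faces. Each of its cells lies in at least two of these faces. The adjacency graph of the faces has minimum degree at least three, so it has a spanning tree with at least $t/4$ end vertices [KW].

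Delete a maximal set of these end faces without losing a cell. Each undeleted end face has a private cell that lies in a deleted face. Thus we can delete $j=\lceil t/(4k+4)\rceil$ faces while keeping connectivity and all cells.

There are at most $n^k(Cn)^{t-j-1}$ choices for the remainder. By the Kruskal–Katona theorem, there are then at most $(Ct^{1/d})^j$ choices for the deleted faces. By (2), the expected number of components is at most $n^d(C(t/n^d)^c)^t$. The sum over $t_0\le t\le c'n^d$ tends to zero for suitable constants $t_0,c'$.

Every vertex of a component lies in at least $k$ of its faces. Equality at every vertex forces the boundary of a simplex, which cannot lie in $T$. Hence there are fewer than $t$ vertices, and (2) also excludes $t<t_0$. ∎

## 3 Light sets

A set of cells is *light* if every ridge lies in at most $\eta n$ of them. The small constant $\eta=\eta(d)$ is chosen below.

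The support of a nonzero coboundary is never light, since every face containing one support cell contains another. Consequently,
$$S\text{ light}\ \Longrightarrow\ \operatorname{rank}_{\mathbb Q}\partial[S,T[S]]=|S|.\tag{4}$$

Let $\Omega$ be a possibly empty set of cells such that
$$\text{every cell outside }\Omega\text{ lies in at most }\eta n\text{ faces meeting }\Omega.\tag{5}$$
Fix $u\ge0$. Call $S$ *closed* if it is light and disjoint from $\Omega$, and all but at most $u$ faces of $T[S]$ meet $\Omega$ or contain two cells of $S$. Components of $S$ are taken through faces of $T$. Write $v(S)$ for the number of vertices of $S$.

**Lemma 7.** *On the event that $T$ is regular, the expected number of closed sets $S$ with $|T[S]|=t$ is at most:*

*(a) $Cn^d\,0.99^t$, if $\Omega=\emptyset$ and $S$ is required to be connected;*

*(b) $Ct^{2k}n^j\,0.99^t$, if in addition $u=0$ and $v(S)\le|S|+j$, where $-1\le j\le d-1$;*

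*(c) $C(C|\Omega|\log n/r)^r\,0.99^t$, if $S$ is required to have $r$ components, each met by a face of $T$ that meets $\Omega$.*

*Proof.* Put $s=|S|$, $A=T[S]$ and $x=t-s$. By (4), $x\ge0$.

We encode $(S,A)$ by an exploration. First list one root face for each component, meeting $\Omega$ in case (c), together with its cells in $S$. Then process the discovered cells in order. At each cell, list the unlisted faces of $A$ containing it, together with their cells in $S$.

A nonroot face is *ordinary*, *branching* or *closing* according as it discovers one, several or no new cells. Let $b$ and $\ell$ count the branching and closing faces. Counting discoveries gives $x\le\ell-b$, so $x,b\le\ell$.

*Many closing faces.* At each cell there are at most $2^dn$ options for a face. Apart from $u$ exceptions, a closing face meets $\Omega$ or contains another previously discovered cell. It therefore has at most $k\eta n$ options.

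Give each face weight $ek/n$, and give each nonexceptional closing face an additional factor $\eta^{-1/2}$. The total weight of all lists at one cell is at most $C$. By (2), the expected number of sets with $\ell\ge\gamma t$ is at most the root factor in the statement times $C^t\eta^{(\gamma t-u)/2}$. For any fixed $\gamma>0$, this suffices when $\eta$ is small.

*Few closing faces.* Suppose that $\ell<\gamma t$. Delete $A$. For each $\tau\in S$, add a new face that is not in $T$, does not meet $\Omega$, and contains $\tau$ but no other cell of $S$. There are at least $((1-C\eta)n)^s$ choices.

The result is independent. Complete it to a hypertree $T'$ with a set $X\subset A$ of $x$ faces. Exactly $s$ faces of $A$ have been removed.

We now count the possibilities given $T'$. Call a ridge *crowded* if it lies in more than $0.36n/d$ leaves of $T'$. Every leaf of $T'$ is a leaf of $T$ or a cell of a face of $A$. By regularity, each crowded ridge lies in at least $cn$ faces of $A$. There are thus at most $Ct/n$ crowded ridges, contained in at most $C\eta t$ cells of $S$.

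Call a removed ordinary face *plain* if its new cell is a leaf of $T'$ containing no crowded ridge. At most $kx$ cells of $S$ are not leaves of $T'$. So all but $C(\gamma+\eta)t$ of the removed nonroot faces are plain.

Run the exploration again, also recording the new faces and $X$. If a processed cell has degree $1+i$ in $T'$, this extra information has at most $2^{ki}$ possibilities. These numbers $i$ sum to at most $kx$.

There are at most $0.36n$ options for a plain face at any cell. Give plain faces weight $2.5/n$, and give other removed nonroot faces weight $2^{-d}/(1000n)$. The total weight of their lists at one cell is at most $e^{0.901}$.

Give removed root faces weight $1/n$ and retained root faces weight one. A retained root has at most $N$ options in case (a), and at most $|\Omega|\log n$ options in case (c). The roots therefore contribute the factor in the statement. Apart from this factor, the number of records is at most
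$$n^s\,(e^{0.901}/2.5)^s\,C^{(\gamma+\eta)t}.$$
A record and $T'$ determine $T$, $S$ and the new faces. Divide by the number of forward choices. Since $e^{0.901}/2.5<0.985$ and $s\ge(1-\gamma)t$, parts (a) and (c) follow by choosing first $\gamma$ and then $\eta$ small.

In case (b), exactly $v(S)-d$ faces introduce new vertices, counting the root as one. So at least $d-j$ of any $s$ faces of $A$ introduce none. In either count, specify $d-j$ such faces separately, taking removed faces in the second count. Each has at most $Ct^2$ descriptions and saves a factor $n$. ∎

Let $\operatorname{Up}(\tau)$ be the smallest set containing $\tau$ that contains the owner of every peeled face meeting it. If $\tau$ is an owner and $T$ is regular, this set has size $n^{o(1)}$. It is connected and closed with $\Omega=\emptyset$ and $u=1$. Its size is at least the round in which the face of $\tau$ is deleted.

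Lemma 7(a) therefore gives a uniform exponential tail for these sizes. Degrees have exponential tails by (2). We obtain the following.

**Lemma 8.** *For any set $E$ of $o(n^d)$ cells, possibly depending on $T$, the union of the sets $\operatorname{Up}(\tau)$, $\tau\in E$, has size $o(n^d)$ in probability. The density $\alpha$ of $G$ is positive, and the expected number of leaves of $K$ is $o(n^d)$.*

For the second assertion, every cell lies in $\operatorname{Up}(\tau)$ for some $\tau$ that is free or in $G$. For the third, apply the tail bound to round $R+1$.

## 4 The entropy of the core

In this section $K$ and $G$ denote more general random objects. For a random set of faces, put $\widehat H(F)=H(F)-\mathbb E|F|\log n$, and use the same notation conditionally. Encoding the difference of two sets shows that
$$F\subset F',\quad \mathbb E|F'\setminus F|=o(n^d)\quad\Longrightarrow\quad\widehat H(F')\le\widehat H(F)+o(n^d).\tag{6}$$

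Choose $\lambda>0$ so that the law $\pi$ with generating function
$$\phi(z)=\frac{e^{\lambda z}-1-\lambda z}{e^\lambda-1-\lambda}$$
has mean $k$. Fix $\alpha\in(0,1]$, and put
$$\nu_0=\frac{\alpha n^d}{d!},\qquad b_*=d\log\frac{k\alpha}e+\log\frac{e^\lambda-1-\lambda}{\lambda^k}.$$

Consider random triples $(\mathcal S,K,f)$. The side information $\mathcal S$ determines a quasirandom set $G$ of cells of density $\alpha$. The set $K$ consists of *$G$-faces*, meaning faces all of whose cells lie in $G$. The cochain $f:G\to\mathbb Z/q$ violates no face of $K$.

Write $D_\tau$ for the degree in $K$. The triple is *admissible* if
$$\mathbb E|K|=\nu_0+o(n^d),\qquad \mathbb E|\{\tau\in G:D_\tau\le1\}|=o(n^d),$$
$$\mathbb E\sum_\tau D_\tau^2=O(n^d),\qquad \mathbb E\sum_\sigma\prod_{\tau\subset\sigma}D_\tau\le\big((k\alpha)^k+o(1)\big)\frac{n^k}{k!}.$$

**Proposition 9.** *Every admissible triple satisfies $\widehat H(K\mid\mathcal S)\le b_*\nu_0+o(n^d)$. If equality holds up to $o(n^d)$, then:*

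*(a) the degree distribution on $G$ tends to $\pi$;*

*(b) $H(f\mid K,\mathcal S)=o(n^d)$;*

*(c) there is a random variable $\mathcal W$ that determines $\mathcal S$, a subgroup $W\le\mathbb Z/q$ and a $(d-2)$-cochain $g$, with the following property. The cochain $f-\delta g$ can be coupled to agree, outside an expected $o(n^d)$ cells, with a cochain $f^*$ whose values on $G$, given $\mathcal W$, are independent and uniform in $W$.*

*Proof.* By (6), we may delete all faces containing a cell of degree greater than $\log\log\log n$. Put $m=\mathbb E|K|$ and $\nu=\mathbb E|G|$.

**Step 1: colours and pinning.** Give each cell $D_\tau$ numbered *ports*, assigned to its faces in uniformly random order. Mark each face independently with probability $\beta$.

Each port has a colour $a$, initially its mark. Each cell has a state $Y$, consisting of its degree and the list of its port colours. We alternate the following two operations on unmarked ports a fixed number of times, ending with a face step.

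- A *cell step* replaces a colour by the state of its cell and its port number.
- A *face step* appends to a colour the multiset of the other colours on its face. The states are then updated.

Marked ports always have the same colour $*$. The alphabets have size $n^{o(1)}$. Let $Z_\tau=(Y_\tau,f(\tau))$ use the final states, with a dummy value outside $G$.

Let $\mathcal W_\ell$ consist of $\mathcal S$, a list of $\ell$ independent uniform vertices, and all $Z_\tau$ at these vertices. Take a uniformly random ordered face of the simplex, with cells $\tau_1,\dots,\tau_k$. The last $d$ cells contain the vertex opposite to $\tau_1$. Hence, conditioning also on positions,
$$I(Z_{\tau_1};Z_{\tau_2},\dots,Z_{\tau_k}\mid\mathcal W_\ell)\le H(Z_{\tau_1}\mid\mathcal W_\ell)-H(Z_{\tau_1}\mid\mathcal W_{\ell+1})+n^{-1+o(1)}.$$
Telescoping gives $\ell\le\sqrt n$ for which this is at most $n^{-1/2+o(1)}$. Put $\mathcal W=\mathcal W_\ell$. Then $H(\mathcal W\mid\mathcal S)=o(n^d)$. By symmetry and Pinsker's inequality, the $k$ variables on a random face are conditionally independent up to an average total variation error $n^{-1/4+o(1)}$.

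We sample a cell of $G$, a port or a face of $K$, biasing the outcome by the number of such objects. Faces receive a uniform vertex ordering, and their cells receive the induced orientations. Let $x$ denote the value of $f$, so that $x_1+\dots+x_k=0$ on a face.

Write $H_{\rm cell}$, $H_{\rm port}$ and $H_{\rm face}$ for entropies under these laws. They are always conditional on $\mathcal W$ and on the position of the sampled cell or face. The position of a port is its cell. Define
$$\mathfrak B=\nu H_{\rm cell}(Y)+mH_{\rm face}(\vec a)-kmH_{\rm port}(a),$$
$$\mathfrak L=\nu H_{\rm cell}(x\mid Y)+mH_{\rm face}(\vec x\mid\vec a)-kmH_{\rm port}(x\mid a).$$

**Step 2: a counting inequality.** A *tuple* is a choice of one port on each cell of a face. Suppose that $kh$ ports are given, and that tuples have weights $w_e\le Cn^{-0.9}$ with total $w_{\rm tot}$. Any random partition $\mathcal P$ of the ports into tuples satisfies
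$$H(\mathcal P)\le\mathbb E\sum_{e\in\mathcal P}\log(1/w_e)+w_{\rm tot}-kh+o(n^d).\tag{7}$$

To see this, reveal the parts in random order. Encode each part with probability proportional to its weight among the available tuples. When a fraction $y$ of the parts remains, the expected available weight is at most $y^kw_{\rm tot}+w'$. Here $w'\le n^{d-0.9+o(1)}$ accounts for tuples with two ports in one part, which must lie on the same face as that part.

With $y_0=n^{-1/(2k)}$, this is at most $\max(y,y_0)^k(w_{\rm tot}+y_0^{-k}w')$. Sum the logarithms, subtract $\log h!$, and use $z^h/h!\le e^z$. This proves (7).

Let $P_\tau$ and $P_\sigma$ be the conditional laws of $\xi=(a,x)$ at a sampled port and of $\vec\xi$ at a sampled face. Let $\mathcal B$ be any set of $G$-faces determined by $\mathcal W$. Given $(Z,\mathcal W)$, apply (7) with
$$w_e=\frac{(1-\frac12\mathbf 1_{\sigma\in\mathcal B})\,P_\sigma(\vec\xi)}{(k\alpha)^dn\prod_i\big(P_{\tau_i}(\xi_i)+n^{-1/(10k)}\big)}.$$

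Put $\bar D_\tau=\mathbb E[D_\tau\mid\mathcal W]$. Approximate conditional independence and admissibility give
$$\mathbb Ew_{\rm tot}\le m-\mathbb E\sum_{\sigma\in\mathcal B}\frac{\prod_{\tau\subset\sigma}\bar D_\tau}{2(k\alpha)^dn}+o(n^d).$$
The error from pinning here is $n^{k-0.9-1/4+o(1)}=o(n^d)$. By Jensen's inequality, the added terms in the denominator change the cross-entropy bound by $o(1)$ per face.

Encode $\mathcal W$, then $Z$, and then the partition. This determines $K$, $f$, the ports and the marks. Writing $h_2$ for binary entropy, we get
$$\begin{aligned}&\widehat H(K\mid\mathcal S)+H(f\mid K,\mathcal S)+\mathbb E\sum_\tau\log D_\tau!+mh_2(\beta)\\&\qquad\le dm\log(k\alpha/e)+\mathfrak B+\mathfrak L-\Delta-\Psi+o(n^d),\end{aligned}\tag{8}$$
where
$$\Delta=\sum_\tau H(f(\tau)\mid\mathcal W)-H(f\mid\mathcal W),$$
$$\Psi=\mathbb E\Big[\sum_{\sigma\in\mathcal B}\frac{\prod_{\tau\subset\sigma}\bar D_\tau}{2(k\alpha)^dn}-|K\cap\mathcal B|\log2\Big].$$
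We used that the total correlation of the $Z_\tau$ is at least that of the values of $f$.

**Step 3: the local structure.** Keep $\mathcal W$ fixed while refining the colours from $a$ to $a'$. In a cell step, only the second positive term of $\mathfrak B$ changes. In a face step, only the first does. By subadditivity, the increase is at most $kmH_{\rm port}(a'\mid a)$, which is exactly the increase of the subtracted term. Thus $\mathfrak B$ never increases.

Introducing the marks costs at most $mh_2(\beta)$, by the same argument. Hence
$$\mathfrak B\le\nu H_{\rm cell}(D)+mh_2(\beta).$$
Among laws on $\{2,3,\dots\}$ with mean $k$, the quantity $H(D)-\mathbb E\log D!$ is uniquely maximized by $\pi$. Its maximum is $\log((e^\lambda-1-\lambda)/\lambda^k)$. Taking $f=0$, $\beta=0$ and $\mathcal B=\emptyset$ in (8) proves the upper bound.

Assume equality from now on. Then the degree law tends to $\pi$ even conditionally on $\mathcal W$ and the position, proving (a).

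With $\beta=0$, each refinement also loses only $o(n^d)$. For a cell step, this says that the new colours on a face are asymptotically independent given the old ones. For a face step, it says the same about the ports of a cell. In both cases, each new colour has the port law conditional on its own old colour.

These relations and the degree law determine all the colour laws recursively. They hold in the Galton–Watson tree whose cells have degree law $\pi$ and whose faces have degree $k$. By induction and Pinsker's inequality,$$\text{the universal cover of the incidence graph converges locally to this tree.}\tag{9}$$

**Step 4: a fractional matching.** Now take $\beta>0$ small. At each marked face, retain only one uniformly chosen incidence.

We use [BLS, Theorem 3]. Suppose that bipartite graphs converge locally to a unimodular Galton–Watson tree whose two degree laws have generating functions $\phi_a,\phi_b$ and equal finite means. Then the fraction of vertices missed by a maximum matching tends to
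$$\max_{0\le z\le1}\Big\{\phi_a\Big(1-\frac{\phi_b'(z)}{\phi_b'(1)}\Big)-1+\phi_b(z)+(1-z)\phi_b'(z)\Big\}.$$

This applies to (9). Take a disjoint union of many independent samples and a cover of large girth. Covers preserve the matching ratio of a bipartite graph, because its matching number equals its fractional matching number.

After the marked faces are modified, the expression to be maximized is
$$\Phi_\beta(z)=\phi\big(1-\beta/k-(1-\beta)z^d\big)-(1-\beta)\big(1-z^k-k(1-z)z^d\big).$$
We have $\Phi_0(0)=\Phi_0(1)=0$ and
$$\Phi_0'(z)=kd\,z^{d-1}\Big(1-z-\frac{e^{\lambda(1-z^d)}-1}{e^\lambda-1}\Big).$$
The bracket vanishes at both endpoints and is negative just after zero. Its second derivative has at most one zero in $(0,1)$, so the bracket has at most one zero there. Thus $\Phi_0<0$ on $(0,1)$.

Moreover, $\partial_\beta\Phi_\beta|_{\beta=0}$ vanishes at $z=0$ and $z=1$. It follows that $\max\Phi_\beta=o(\beta)$ as $\beta\to0$.

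Assign each face to its matched cell, or to any retained incidence if it is unmatched. Average over the retained incidences. This gives port weights $\theta_0\in[0,1]$ that sum to one on every face and equal $1/k$ on marked faces. Their sums on cells differ from one by $o(\beta)$ on average.

Replace $\theta_0$ by its conditional expectation $\theta$ given the colour alone. After a face step, the sums on faces are still exactly one. After a cell step, the average error on cells is still $o(\beta)$.

These conditional expectations form a bounded martingale. Among the first $L$ face steps, one therefore changes them by at most $L^{-1/2}$ in $L^2$. Stop at that step, with $L=\lceil\beta^{-4}\rceil$. Then $\theta=\theta(a)$ has all the properties listed for $\theta_0$.

**Step 5: the values of the cochain.** On a face, any $d$ of the values determine the last. Given the colours, $\mathcal W$ and the position, we therefore have
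$$H(\vec x)=\sum_i(1-\theta_i)H(x_i)-\sum_j\theta_jI_j,$$
where $I_j\ge0$ is the total correlation of the values other than $x_j$.

We make two further comparisons. Conditioning on the face gives more information than conditioning on a port's colour and cell. Conditioning on the cell state and port number also gives more information than the colour. Since $\theta$ is a function of the colour, these comparisons remain valid with weights $1-\theta$ and $\theta$, respectively.

Let $h_{\rm cell}$ be the entropy of $x$ for the given value of $(Y,\mathcal W,\tau)$. Substitution gives
$$\mathfrak L\le\nu\,\mathbb E_{\rm cell}\Big[h_{\rm cell}\Big(1-\sum_{\rm ports}\theta\Big)\Big]-c\beta m\,\mathcal E\le\big(o(\beta)-c\beta\mathcal E\big)n^d.\tag{10}$$
Here $\mathcal E\ge0$ is the average, over marked faces, of the sum of the $I_j$ and the relative entropies lost in the two comparisons.

Let $n\to\infty$ and then $\beta\to0$, and choose a diagonal sequence. Inequalities (8) and (10) give (b), together with
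$$\Delta=o(n^d),\qquad \mathcal E=o(1),\qquad \Psi\le o(n^d)\ \text{ for every }\mathcal B.$$

The colours on a marked face carry no information. Thus $\mathcal E=o(1)$ says that, given $\mathcal W$ and the position of a marked face, any $d$ of its values are nearly independent. Their laws depend only on their own cells and $\mathcal W$, and remain nearly unchanged when the degree is also given.

The marks are independent given $(\mathcal S,K,f)$, and $H(\mathcal W\mid\mathcal S)=o(n^d)$. For fixed $\beta$, conditioning a sampled face on being marked therefore changes the law of $(\mathcal S,K,f,\mathcal W,\sigma)$ by $o(1)$. So the same conclusions hold for unconditioned faces. The individual laws may be taken to be those of $f(\tau)$ given $\mathcal W$.

Suppose that $k$ variables sum to zero and any $d$ of them are independent. At each character, the absolute values of their Fourier coefficients satisfy $r_j=\prod_{i\ne j}r_i$. Since $d\ge2$, they are all zero or all one. The variables are therefore uniform on cosets of a common subgroup.

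By compactness, we obtain cosets $C_\tau$, determined by $\mathcal W$, whose uniform laws approximate the conditional laws of $f(\tau)$ on average. On all but an expected $o(n^d)$ faces of $K$, these cosets belong to one subgroup and their oriented sum is that subgroup.

Let $\mathcal B$ consist of the $G$-faces on which this fails. We have $\bar D_\tau\ge1/2$ on almost all of $G$. The bound on $\Psi$ therefore gives $\mathbb E|\mathcal B|=o(n^k)$.

**Step 6: the cosets.** By quasirandomness, almost every pair of cells of $G$ is joined by $\Theta(n^d)$ chains of $G$-faces through $d$ new vertices. Only $o(n^{3d})$ chains in total use a face of $\mathcal B$. Thus almost all $C_\tau$ are cosets of the same subgroup $W$. Regard them as a cochain $y$ with values in $(\mathbb Z/q)/W$.

Similarly, almost every copy in $G$ of a fixed $(d-1)$-cycle can be coned off by $G$-faces outside $\mathcal B$. Hence $y$ vanishes on it.

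For a cell $\tau$ of the simplex, consider the vertices $w$ for which the cone $w*\partial\tau$ lies in $G$. Applying the last observation to suspensions shows that $y(w*\partial\tau)$ has the same value $\bar y(\tau)$ for almost all such $w$, for almost every $\tau$.

We have $\bar y=y$ on almost all of $G$. Using a common cone vertex for the cells of a face gives $\delta\bar y=0$ on almost all faces. By (1), $y$ agrees with a coboundary almost everywhere. Lift this coboundary to $\delta g$.

The values of $f-\delta g$ are now nearly uniform on $W$, and their total correlation is $\Delta=o(n^d)$. Marton's inequality [Ma] couples a law on $r$ coordinates to the product of its marginals with expected Hamming distance at most $\sqrt{r\Delta/2}$. This proves (c). ∎

**Lemma 10.** *For every quasirandom $G$ of density $\alpha$, there is an admissible random set $K'$ of $G$-faces with $\widehat H(K')\ge b_*\nu_0-o(n^d)$.*

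*Proof.* Fix a small $\varepsilon>0$. Give the cells of $G$ independent numbers $D^*_\tau$ of ports, with law $\pi$ conditioned to be at most $1/\varepsilon$. This function is quasirandom with mean $c_0=k\alpha+o_\varepsilon(1)$.

Put $c_i=c_0e^{-i\varepsilon}$. In round $i$, for $0\le i<\varepsilon^{-2}$, choose each available tuple independently with probability $\varepsilon/(c_i^dn)$. Remove all ports of the chosen tuples.

Inductively, the number of available ports is quasirandom with mean $c_i$. Indeed, almost every port lies in $(c_i^d+o(1))n$ tuples and survives with probability $e^{-\varepsilon}+o(1)$. Survival at any fixed collection of distinct cells is asymptotically independent, since two cells share only boundedly many tuples.

Round $i$ chooses $(\varepsilon c_i+o(1))n^d/k!$ tuples in expectation. Its entropy per tuple is $\log(ec_i^dn/\varepsilon)+o(1)$. Forgetting the round number costs at most $-\log((1-e^{-\varepsilon})e^{-i\varepsilon})$ per tuple. The union thus has normalized entropy, given $D^*$, at least
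$$\frac{c_0n^d}{k!}\int_0^\infty e^{-y}\big(\log(ec_0^d)-ky\big)\,dy-o_\varepsilon(1)n^d=d\nu_0\log\frac{k\alpha}e-o_\varepsilon(1)n^d.$$

Discard overlapping tuples and repeated faces. These form an expected $O(\varepsilon)$ fraction, and discarding them costs $o_\varepsilon(1)n^d$ in normalized entropy. Let $K'$ be the resulting set of faces.

Its degrees are at most $D^*_\tau$, with expected total deficit $O(\varepsilon)n^d$. Given $K'$, recovering $D^*$ and the ports costs at most $\mathbb E\sum\log D_\tau^*!+o_\varepsilon(1)n^d$. Add the entropy of $D^*$, subtract this cost, and let $\varepsilon\to0$ slowly. Admissibility follows from the bounds on the degrees. ∎

## 5 Approximate cocycles

We return to the hypertree $T$ and its peeling.

**Proposition 11.** *For every $q$ and $\varepsilon>0$, there is $\varepsilon'>0$ such that whp the following holds. Every $\mathbb Z/q$-valued cochain violating at most $\varepsilon'n^d$ faces of $T$ either has absolute bias at most $\varepsilon$, or differs from a coboundary on at most $\varepsilon n^d$ cells.*

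*Proof.* We first show that the equality case of Proposition 9 applies to $K$, even after conditioning $T$ on an event of probability bounded away from zero.

Put $\mathcal S=(T\setminus K,G)$. This determines the owners. Lemmas 5 and 8 give admissibility. If $\mathcal C$ is the set of hypertrees, then
$$\widehat H(T)\ge\log|\mathcal C|-N\log n-O(1).\tag{11}$$

A flat of rank $N-i$ contains at most $(N-i)n/k$ faces, since its intersection with an unconditioned hypertree has size at most $N-i$. At least $in/k$ faces lie outside it. Thus an independent set of size $N-j$ has at least $(n/k)^j$ completions. Double counting shows that every random independent set $F$ with $\mathbb E|F|=N-o(n^d)$ satisfies
$$\widehat H(F)\le\log|\mathcal C|-N\log n+o(n^d).\tag{12}$$

Given $\mathcal S$, sample $K'$ from Lemma 10. Apply Proposition 9(b) to a uniform $\mathbb F_2$-valued cochain on $G$ violating no face of $K'$. It follows that $K'$ has expected rank $\nu_0-o(n^d)$ over $\mathbb F_2$, and hence over $\mathbb Q$.

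The peeled faces remain independent modulo $K'$. By (6), inequality (12) therefore also holds for $T''=(T\setminus K)\cup K'$.

Specify the cells of $G$ having degree at most one in $K'$. This costs $o(n^d)$ entropy. Peeling $T''$ to exhaustion without using these cells deletes exactly $T\setminus K$. We can thus recover $\mathcal S$ and $K'$. Comparing with (11) gives
$$\widehat H(K\mid\mathcal S)\ge b_*\nu_0-o(n^d).$$

Now suppose that the proposition fails. Along a subsequence, condition on the existence of a counterexample $f$ with $o(n^d)$ violations. Delete the violated faces from $K$ and apply (6) and Proposition 9(c).

Extend $f^*$ by zero on free cells, and then to the owners so that no peeled face is violated. By Lemma 8, $f-\delta g$ and $f^*$ differ on only $o(n^d)$ cells in probability. If $W=0$, then $f$ is close to a coboundary.

Suppose that $W\ne0$. Take two random faces of the simplex. Express the values of $f^*$ on their cells in terms of values on $G$, by following owned faces. By regularity, whp these expansions are disjoint trees containing no free cell.

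Some value on $G$ therefore occurs with coefficient $\pm1$ in the difference of the two values of $\delta f^*$. Given $\mathcal W$, this value is uniform in $W$ and independent of the others. The expected squared bias of $f^*$ is $o(1)$. Both cases contradict the choice of $f$. ∎

## 6 Cocycles with small support

**Lemma 12.** *Fix $q,u$ and a sequence $\varepsilon_n\to0$. Whp the following holds. If a $\mathbb Z/q$-valued cochain violates at most $u$ faces of $T$, has minimal support modulo coboundaries, and has support size at most $\varepsilon_nn^d$, then its support is light.*

*Proof.* Let $\mathcal H$ be a nonempty family of nonempty sets of size less than $d$. Let $\Omega$ consist of the cells containing a member of $\mathcal H$, and put
$$\omega=\sum_{\rho\in\mathcal H}n^{d-|\rho|}.$$
Then $|\Omega|\le\omega$ and $\omega\ge n$. There are at most $\exp(O(\omega\log n/n))$ families with a given $\omega$.

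Define $X_{\mathcal H}(F)$ as the maximum of
$$\frac1n\big|\{\sigma:\sigma\text{ meets }\Omega,\ \delta h(\sigma)\ne0\}\big|-R^{1/4}\big|\{\sigma\in F:\delta h(\sigma)\ne0\}\big|.\tag{13}$$
The first count is over the full simplex. The maximum is over $\mathbb Z/q$-valued cochains $h$ supported on at most $\varepsilon_nn^d$ cells, all within distance $2R+2$ of $\Omega$ in $F$.

Lemma 4 applies: when a face is deleted, we can set $h$ to zero within distance $2R+2$ of it. A union bound shows that whp, simultaneously for all $\mathcal H$,
$$|X_{\mathcal H}(T^\circ)-\mathbb EX_{\mathcal H}(T^\circ)|\le\omega/R.\tag{14}$$

In Lemma 7(c), if $t\ge\omega/\sqrt R$ and $r\le t/R$, the root factor is $e^{o(t)}$. Another union bound gives the following whp, for all $\mathcal H$ satisfying (5):

$(*)$ If $S'$ is closed, and each of its components has more than $R$ cells and is met by a face of $T$ meeting $\Omega$, then $|T[S']|<\omega/\sqrt R$.

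Assume these events and regularity. Suppose that $f$ is a counterexample, with support $S$. For a large constant $C_0$, put $\eta_j=\eta(\eta/C_0)^{d-1-j}$. A set of size $j<d$ is *heavy* if it lies in more than $\eta_jn^{d-j}$ cells of $S$. The empty set is not heavy, but some ridge is.

Let $\mathcal H$ be the family of inclusion-minimal heavy sets. Then $\omega=O(|S|)$, and $S\setminus\Omega$ is light. A nonheavy set of size $j-1$ has at most $d\eta_{j-1}n/\eta_j$ heavy extensions by one vertex. Hence (5) holds.

Keep $f$ on $\Omega$ and on those components of $S\setminus\Omega$ that have at most $R$ cells and are met by a face of $T$ meeting $\Omega$. Set it to zero elsewhere, obtaining $h$. By $(*)$, $h$ violates at most $u+\omega/\sqrt R$ faces of $T$.

For $\rho\in\mathcal H$ of size $j$, the cochain induced by $f$ on the link of $\rho$ has minimal support. By (1), its coboundary has at least $\eta_jn^{k-j}/(2d)$ nonzero entries. Support cells containing all but one vertex of $\rho$ can cancel at most $j\eta_{j-1}n^{k-j}$ of these entries. Summing over $\rho$ gives $X_{\mathcal H}(T)\ge c\omega$.

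By symmetry and (14), every image of $\mathcal H$ under a vertex permutation satisfies the same bound, with a smaller $c$. Each image supplies a cochain with support $o(n^d)$ and at most $\omega/R^{1/4}$ violations in $T$. Its coboundary is nonzero on at least $c\omega n$ of the at most $\omega n$ faces meeting the corresponding image of $\Omega$.

Choose such cochains successively, and let $U$ be the union of the supports of their coboundaries. As long as $U$ has density less than a small constant $c'<1/8$, averaging over permutations gives a choice that adds at least $c\omega n/2$ faces. Each choice adds $o(n^k)$ faces. After $O(n^d/\omega)$ choices, the density of $U$ lies in $[c',2c']$.

A uniformly random linear combination of these cochains has nonzero coboundary on at least half of $U$ in expectation. We thus obtain a cochain with $o(n^d)$ violations in $T$ whose coboundary has density between $c'/2$ and $1/4$. This contradicts Proposition 11. ∎

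For any complex $F$, let $L(F)$ be the group of characters of $\Gamma(F)$ generated by its local cocycles.

**Lemma 13.** *Fix $q,u$, and let $A$ be a uniform $u$-element subset of $K$. Whp:*

*(a) $M_dL(T)=0$, and the supports of the local cocycles of $T$ cover $o(n^d)$ cells;*

*(b) no face of $A$ meets the support of a local cocycle of $T-A$;*

*(c) every character $\Gamma(T-A)\to\mathbb Z/q$ outside $L(T-A)$ has bias $o(1)$, uniformly.*

*Proof.* We use Lemma 7 with $\Omega=\emptyset$. Whp every connected closed set has $|T[S]|\le\log^2n$.

Part (b) of that lemma, with $j=d-1$, gives the bound on the union of the supports. With $j=-1$, it shows that whp every support component $S$ of a local cocycle satisfies $v(S)\ge|S|$.

Every nonempty $S'\subset S$ then satisfies $v(S')\ge|S'|$. Indeed, we can grow $S'$ to $S$ by adding adjacent cells, each bringing at most one vertex. By (4), we may choose a nonsingular square submatrix of $\partial[S,T[S]]$. Its components are blocks, so the cocycle is killed by $M_d$. This proves (a).

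Next consider connected closed sets $S$ met by $A$, such that every face of $T[S]\setminus A$ contains two cells of $S$. The expected number with $|T[S]|>R$ is at most $C\sum_{t>R}t\,0.99^t=o(1)$.

Whp the faces of $A$ have disjoint tree neighbourhoods of radius $3R$. A set with $|T[S]|\le R$ would therefore form a tree met by exactly one $\sigma\in A$. Root it at $\sigma$. Every face has a child cell in $S$, so peeling deletes $\sigma$ within $R$ rounds. This contradicts $\sigma\in K$ and proves (b).

By Proposition 11 and Lemma 12, a character whose bias is not $o(1)$ has a light representative. Its support components are closed, so they have size at most $\log^2n$. This proves (c). ∎

## 7 Finishing the proof of Theorem 2

Part (b) is contained in Lemma 13(a).

Fix $u$. Let $Q$ run through the factorials so slowly that Lemma 13 holds with $q=Q$. Call $(T,A)$ a *good pair* if $A\subset T$ has $u$ elements and $F=T-A$ has the following properties, with fixed error terms tending to zero:

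- $M_dL(F)=0$;
- the supports of the local cocycles of $F$ cover $o(n^d)$ cells, and no face of $A$ meets them;
- every character $\Gamma(F)\to\mathbb Z/Q$ outside $L(F)$ has bias $o(1)$.

For a good pair, $T$ and $F$ have the same local cocycles.

Whp almost every $u$-element subset of $K$ gives a good pair. Whp no set containing a peeled face does, because deleting that face creates a local cocycle supported in $\operatorname{Up}$ of its owner.

The number of good choices is thus $(\alpha^u+o(1))\binom Nu$ whp, and it never exceeds $\binom Nu$. Under the uniform measure on good pairs, $T$ is therefore uniform up to $o(1)$ in total variation. Up to the same error, $A$ is a uniform $u$-element subset of $K$.

Condition on $F$, and let $\Gamma^0\le\Gamma(F)$ be the common kernel of $L(F)$. Call a face *allowed* if it meets no support of a local cocycle of $F$. Almost all faces are allowed, and their boundaries lie in $\Gamma^0$. Moreover,
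$$\Gamma_n^{\rm glob}=\Gamma^0/\langle\partial\sigma:\sigma\in A\rangle.$$

Since $M_d\Gamma(F)\subset\Gamma^0$, every nontrivial character of $\Gamma^0$ of order dividing $Q/M_d$ extends to a character of $\Gamma(F)$ of order dividing $Q$. The extension lies outside $L(F)$. Hence
$$\text{each such character has mean }o(1)\text{ on a random oriented allowed face.}\tag{15}$$

In particular, any surjection $\Gamma^0\to\mathbb Z$ vanishes on such a face with probability at most $M_d/Q+o(1)$. Thus $u$ independent allowed faces complete $F$ to a hypertree whp. Given $F$, we may consequently treat $A$ as $u$ independent allowed faces.

Fix a prime $p$. Let $t=\dim\Gamma^0[p]$, and let $D$ be the $p$-rank of $\Gamma_n^{\rm glob}$. The group $\Gamma^0/p\Gamma^0$ has dimension $u+t$. By (15), in the independent model,
$$\mathbb E[p^D\mid F]\le1+p^{u+t}(1/p+o(1))^u\le1+2p^t.$$
Therefore
$$\mathbb P(D-t\ge\ell)\le3p^{-\ell}+o(1).\tag{16}$$

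The map $z\mapsto\partial z/p$, applied to integral lifts, identifies the $d$-cycles of $T$ modulo $p$ with $\Gamma_n[p]$. Under this identification, $\Gamma_n^{\rm glob}[p]$ is a space of dimension $D$. Its subspace of cycles vanishing on $A$ has dimension $t$.

Every nonzero cycle is supported in $K$ and has at least $cn^d$ faces, by Lemma 6. Reveal $A$ one face at a time. Until the space becomes zero, each face lowers its dimension with probability at least $c$. Together with (16), this gives
$$\mathbb P(t>0)\le3p^{-\ell}+\mathbb P(\operatorname{Bin}(u,c)<\ell)+o(1).\tag{17}$$
This is arbitrarily small when first $\ell$ and then $u$ are large.

Fix a modulus $q$. Outside an event of arbitrarily small probability, $\Gamma^0/q\Gamma^0\cong(\mathbb Z/q)^u$. By (15), the new relations are asymptotically independent and uniform in this group.

The cokernel of a Haar random $u\times u$ matrix over $\mathbb Z_p$ converges to $\mu_p$ as $u\to\infty$ [FW]. Taking $q$ to be a product of sufficiently high prime powers proves (a).

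For (c), note that the event $\Gamma_{n,p}^{\rm loc}\cong B$ is determined by $F$. On this event, the rank of $\Gamma_{n,p}$ is tight by (a). The argument for (17) shows that, for large $u$, deleting $A$ destroys all cycles modulo $p$ except with small probability.

Thus $\Gamma(F)\otimes\mathbb Z_p\cong\mathbb Z_p^u$. Modulo any fixed power of $p$, the new relations are asymptotically uniform in the kernel of a surjection onto $B$. All such surjections are equivalent under $\mathrm{GL}_u(\mathbb Z_p)$. The limiting probability of obtaining $B'$ is therefore
$$\frac{|B|^u\,|\operatorname{Sur}(B',B)|}{|\operatorname{Sur}(\mathbb Z_p^u,B)|}\ \mathbb P(\text{a Haar }u\times u\text{ matrix has cokernel }B').$$
Letting $u\to\infty$ proves (c).

If $p\nmid M_d$, parts (a) and (b) give the Cohen–Lenstra limit. For the converse, we first show that the leaf probability $p_1$ is bounded away from zero.

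Suppose that $p_1\to0$. Then only $o(n^d)$ faces are deleted in any fixed number of rounds. The tail bound preceding Lemma 8 gives $\alpha=1$. By Proposition 9(a), a given cell $\tau$ has degree two with probability bounded below.

By the case $u=1$ above, almost every face of $K$ can be replaced by almost every face of the simplex. Replace one face at $\tau$ by a face not containing $\tau$. There are $(1-o(1))\binom nk$ choices, and each resulting hypertree arises in at most $Nn$ ways. This gives $p_1\ge c$, a contradiction.

Now let $(S,A)$ be a block with $p\mid\det\partial[S,A]$. Put $s=|S|$ and $v=v(S)$. Let $X$ count its copies satisfying $T[S]=A$.

If all cells of $S$ are leaves, replacing their faces by $A$ gives a hypertree. This operation is at most $n^s$-to-one. Quasirandomness of the leaves therefore gives $\mathbb EX\ge cn^{v-s}$.

By connectivity, every nonempty $A'\subset A$ spans at least $|A'|+v-s$ vertices. Applying (2) to pairs of copies gives $\mathbb EX^2\le Cn^{2(v-s)}$. The Paley–Zygmund inequality, used as in [M1], shows that $X\ge cn^{v-s}$ with probability bounded below.

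Each copy supports a nonzero local class modulo $p$. Hence $|\Gamma_{n,p}|\ge p|\Gamma_{n,p}^{\rm glob}|$ with probability bounded below. Since the smaller group converges to $\mu_p$, the larger one cannot.

If $p\mid M_{d-1}$, use the cone over a block of the preceding dimension. Then $v>s$. By regularity, each copy overlaps only $n^{o(1)}$ others. With probability bounded below, there are therefore $\lfloor\sqrt n\rfloor$ disjoint copies. Their union is light, so their classes are independent. This completes the proof of (d). ∎

## 8 The proof of Theorem 3

Call a face of a block *double* if it contains exactly two cells of $S$, and *multiple* otherwise. For nonempty $S'\subset S$, put
$$\operatorname{ex}(S')=|S'|-v(S')+d-1.$$
Adding an adjacent cell raises this by zero if the cell brings a new vertex, and by one otherwise. Thus $\operatorname{ex}(S')\le\operatorname{ex}(S)\le d-1$.

Explore a block from one cell. At least $|S|-d$ faces introduce a new vertex, and at most $d-1$ of them introduce several cells. The others are double faces, each introducing its own new cell.

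Eliminate these equations. At most $2d-1$ equations remain, each with coefficient vector of $\ell^1$-norm at most $k$. The determinant is thus at most $k^{2d-1}$ in absolute value. This proves the bound on prime powers.

Coning a block preserves its matrix up to signs, so $M_d\mid M_{d+1}$. The edges of a $5$-cycle, with its five triples of consecutive vertices, form a block of determinant $\pm2$. This is the example from [M1].

Next take a triangle $abc$ and two $5$-cycles $abcxy$ and $bcax'y'$. Use their nine edges and their nine distinct consecutive triples. The double faces identify the three cyclically oriented values on $abc$, so the determinant is $\pm3$. There are seven vertices. Coning twice gives $3\mid M_4$.

Repeated doubling and the binary expansion of $p$ give a presentation of $\mathbb Z/p$ of length $O(\log p)$. Triangulate its presentation complex with $O(\log p)$ faces. Take a nonzero cocycle modulo $p$ that vanishes on a spanning tree.

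The boundary rows on its support are independent over $\mathbb Q$. A component of a nonsingular square submatrix satisfies all the conditions for a block except possibly the last, and its determinant is divisible by $p$. Coning $O(\log p)$ times supplies the last condition.

It remains to exclude odd primes when $d\le3$. Suppose that a block has determinant divisible by an odd prime $p$. Pass to the support of a solution modulo $p$, and then to a component of a nonsingular square submatrix. We may thus assume that the solution is nowhere zero.

We have $\operatorname{ex}(S)\le2$. Any two cells of a face contain all its vertices, so:

$(\dagger)$ If $\operatorname{ex}(S')=2$, then every cell of $S$ belonging to a multiple face lies in $S'$.

A face with four cells in $S$ is therefore the only multiple face. Otherwise, there are at most two multiple faces. To see this, start with the three cells of one, follow a shortest path to a second, and add its remaining two cells in either order. The excess is now two. A third multiple face would have to contain the last cell added in both orders, and would equal the second.

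The double faces divide $S$ into connected classes. Since $p$ is odd, each class has a solution of its double equations with values $\pm1$. Nonsingularity and $|A|=|S|$ imply that the double faces form a forest, and that the number of classes equals the number of multiple faces. Eliminating the double equations leaves a matrix of size one or two.

Within a class, transport an ordering of the vertices by placing each incoming vertex in the position of the outgoing one. This preserves the oriented value of the solution. Say that a vertex is *kept* between two cells if every cell on the path between them contains it.

Two cells of a face contribute opposite signs if all their common vertices have the same positions. In particular, they do so if all these vertices are kept. Also, counting incidences shows that the excess of a subtree is
$$\sum_w\big(\#\{\text{components formed by its cells containing }w\}-1\big).\tag{18}$$

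We claim that some multiple face has exactly three cells in $S$, all in one class and with equal signs. For a matrix of size one, this follows because its entry is a nonzero multiple of $p$ and a sum of three or four signs.

For size two, suppose that the claim fails. Each row then has absolute values $(2,1)$ or $(1,2)$, since the solution is nowhere zero. Take one row, say of type $(2,1)$. The path between its two cells of equal sign has excess at least one. Adding the third cell gives excess two. By $(\dagger)$, the other row also has type $(2,1)$. The determinant is $0$ or $\pm4$, a contradiction.

Let the three cells be $\sigma-a$, $\sigma-b$ and $\sigma-c$. If $d=2$, none of $a,b,c$ is kept between the two cells containing it. Formula (18) then gives excess at least three.

If $d=3$, write $\sigma=\{a,b,c,w\}$. There are three cases.

- If $w$ is kept between all pairs, then none of $a,b,c$ is kept, and the excess is again at least three.
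- If $w$ is kept between no pair, it contributes two to (18). So $a,b,c$ are all kept. The median of the three cells in the tree is then $\{a,b,c\}$, a fourth cell of $\sigma$ in $S$.
- Suppose that $w$ is kept only between $\sigma-a$ and $\sigma-b$. Then $c$ is not kept, so $a$ and $b$ are kept. Equal signs force the position of $w$ in $\sigma-c$ to equal the position of $c$ in both other cells. Those two cells then contribute opposite signs.

Each case is impossible. Hence $M_2$ and $M_3$ are powers of two. ∎
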